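\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\Prob}[1]{\mathbb{P}\left(#1\right)}
\newcommand{\Step}{\textsc{Step}}
\newcommand{\Chunk}{\textsc{Chunk}}
\newcommand{\Block}{\textsc{Block}}
\newcommand{\Run}{\textsc{Run}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\cA}{\mathcal{A}}

\title{Black-box Concurrent Zero Knowledge in $O(\log n)$ Rounds\\ and the Optimal Cost of Rewinding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V^*$ be a verifier that interleaves many sessions of an interactive proof, and sends a total of $T$ messages on an input of length $n$. In 2002, Prabhakaran, Rosen and Sahai \cite{prs} gave a proof system for $\NP$ with $\omega(\log n)$ rounds in which every such verifier can be simulated in a black-box way, while Canetti, Kilian, Petrank and Rosen \cite{ckpr} had ruled out $o(\log n/\log\log n)$ rounds for languages outside $\BPP$. We close this gap. Our main result is that the super-logarithmic number of rounds is unnecessary: assuming collision-resistant hash functions, $\varepsilon\log n+O(1)$ rounds suffice for every $\varepsilon>0$, with strict polynomial-time simulation and negligible error. It follows from a new simulator for the protocol of \cite{prs}, which makes $T^{O(1+\log T/N)}$ queries when the protocol has $N$ rounds. The simulator runs each part of the interaction several times, and only afterwards draws at random the run to be continued. We then prove that this exponent is optimal up to a constant factor. The round complexity of black-box concurrent zero knowledge is thus $\Theta(\log n)$ when the degree of the simulator's running time may depend on the polynomial $T$, and $\omega(\log n)$ rounds are necessary and sufficient when it may not.
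\end{abstract}

\section{Introduction}

Concurrent zero knowledge, introduced by Dwork, Naor and Sahai \cite{dns}, requires a proof to reveal nothing to a verifier that opens many sessions and controls their schedule. A black-box simulator gains its advantage by rewinding the verifier. When sessions are nested, rewinding one of them forces it to simulate the inner ones again, and additional rounds are needed to keep this recursion under control. Richardson and Kilian \cite{rk} obtained protocols with $n^\varepsilon$ rounds. This was reduced to $\omega(\log^2 n)$ by Kilian and Petrank \cite{kp}, and to $\omega(\log n)$ by Prabhakaran, Rosen and Sahai \cite{prs}, whose analysis was later simplified in \cite{ptv}. On the negative side, the constant lower bounds of \cite{kpr,rosen} were raised to $\Omega(\log n/\log\log n)$ in \cite{ckpr} (see also \cite{cpt}). A constant number of rounds is possible with quasi-polynomial simulation \cite{pv}, and these lower bounds do not apply to simulators that use the code of the verifier \cite{barak}. For polynomial-time black-box simulation, the bounds of \cite{prs} and \cite{ckpr} are, to our knowledge, still the best available.

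There are two reasons why the simulator of \cite{kp,prs} stops at $\omega(\log n)$. First, a session can waste a round at each of the $\log T$ levels of its recursion, and $\log T$ may be any multiple of $\log n$. Second, each remaining round only halves the probability of failure, which must be negligible in the end.

We remove both obstacles by alternating two ways of rewinding. Section~\ref{sec:short} treats the challenges that the verifier answers quickly, using look-aheads as in \cite{rk}. Section~\ref{sec:long} treats the others with the recursive halving of \cite{kp}, modified in one respect: each block is run $M$ times, and the run to be continued is selected \emph{at random, after all runs are over}. The symmetry between runs, which \cite{prs,ptv} exploit by permuting random tapes, then belongs to the algorithm itself, and it remains exact when some runs fail. Failed runs can therefore be tolerated, and this lets us stack the two mechanisms to any depth with a fixed number of rounds. Section~\ref{sec:lower} gives a matching lower bound. For a protocol with $N$ rounds, we obtain the following.
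\begin{enumerate}
\item \textbf{Upper bound:} For any $N=\Omega(\log n)$, the protocol of \cite{prs} can be simulated with $T^{O(1+\log T/N)}$ queries, which is polynomial for every polynomial $T$ (Theorem~\ref{th:upper}).
\item \textbf{Lower bound:} Outside $\BPP$, every black-box simulator needs time $T^{\Omega(\log T/N)-O(1)}$ for infinitely many $n$. In particular, no fixed polynomial in $n$ and $T$ suffices when $N=O(\log n)$ (Theorem~\ref{th:lower} and Corollary~\ref{cor:lower}).
\end{enumerate}

\paragraph{Notations}
Logarithms are in base $2$, and $\Bin(K,y)$ is a binomial random variable with $K$ trials and success probability $y$. In a rooted tree, every node counts as one of its own descendants, and the \emph{height} of a node is its largest distance to a descendant. Round complexities are polynomially bounded and computable in time polynomial in $n$. Computational security is against polynomial-size circuits.

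\section{Concurrent zero knowledge: setup and notations}\label{sec:setup}

Let $(P,V)$ be an interactive proof or argument for a language $L$, with negligible completeness and soundness errors. A \emph{round} consists of a message of the verifier and the reply of the prover. A \emph{concurrent verifier} $V^*$ is a deterministic polynomial-size circuit, with its coins and auxiliary input hard-wired. Given the transcript so far, it either halts or sends a message in a session of its choice. The prover replies at once, and uses independent coins in different sessions. We say that $V^*$ is \emph{$T$-bounded} if it never sends more than $T(n)$ messages.

Following \cite{ckpr}, the protocol is \emph{black-box concurrent zero knowledge} if, for every polynomial $T$, there is a probabilistic polynomial-time oracle machine $S_T$ such that, for $x\in L$ and every $T$-bounded $V^*$, the output of $S_T^{V^*}(x)$ is computationally indistinguishable from the real transcript. The protocol itself does not depend on $T$, and an oracle call counts as one step. We say that the overhead is \emph{uniform} if there is a constant $a$ such that each $S_T$ runs in time at most $(nT)^a$ for large $n$. Our upper bound gives strict time bounds, and our lower bound also holds for expected time.

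\begin{algorithm}[t]
\caption{The protocol $\Pi_N$ of \cite{prs}}\label{alg:protocol}
\begin{algorithmic}[1]
\STATE $V$ opens the session, and $P$ sends a commitment key.
\STATE $V$ draws $e\in\{0,1\}^n$ and, for $j\leq N$ and $i\leq n$, a random pair with $e^0_{j,i}\oplus e^1_{j,i}=e$. It sends $\rho$ and commitments to $e$ and to all the shares.
\FOR{$j=1,\dots,N$}
\STATE \emph{Slot $j$:} $P$ sends a uniform $r\in\{0,1\}^n$, and $V$ opens $e^{r_i}_{j,i}$ for all $i\leq n$.
\ENDFOR
\STATE $P$ sends the first message $\alpha$ of the three-message proof.
\STATE $V$ opens all its commitments. If every pair of shares sums to $e$, then $P$ sends the response $z$ to the challenge $e$, and $V$ checks $(\alpha,e,z)$.
\end{algorithmic}
\end{algorithm}

The protocol of \cite{prs} is recalled in Algorithm~\ref{alg:protocol}. The prover closes a session as soon as it receives an invalid message. The protocol uses two standard tools, both of which exist if collision-resistant hash functions do.
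\begin{itemize}
\item A two-message commitment scheme, which is statistically hiding for every key sent by the receiver, and computationally binding for an honestly generated key \cite{hm}.
\item A three-message proof $(\alpha,e,z)$ for $L\in\NP$ with negligible soundness error, namely $n$ parallel copies of Blum's protocol \cite{blum} with Naor's commitments \cite{naor}, whose initial random string we denote by $\rho$. There is a polynomial-time algorithm $\mathrm{HV}$ such that, for every $x\in L$, witness, $\rho$ and $e$, the output of $\mathrm{HV}(x,\rho,e)$ is computationally indistinguishable from the honest pair $(\alpha,z)$ for the challenge $e$.
\end{itemize}
The protocol $\Pi_N$ has $N+3$ rounds, and it is a proof system for every $N$. Indeed, the slots open one share of each pair, so the view of any prover is statistically close to independent of $e$ when it sends $\alpha$. The earlier results can now be stated as follows.

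\begin{theorem}[from \cite{prs,ckpr}]
If $N=\omega(\log n)$, then $\Pi_N$ is black-box concurrent zero knowledge with uniform overhead. If $L$ has a black-box concurrent zero-knowledge proof or argument with $o(\log n/\log\log n)$ rounds, then $L\in\BPP$.
\end{theorem}

Neither statement is used in our proofs.

\section{A simple strategy for short slots}\label{sec:short}

In this section and the next, we fix $x\in L$ and a $T$-bounded verifier for $\Pi_N$, where $N\geq4$ and $T\geq\max\{n,N\}$.

A \emph{node} is a transcript, up to the latest action of the verifier, together with the private state of the prover. A \emph{step} from a node replies to the pending message and queries $V^*$ for its next action. Steps are idle once $V^*$ has halted, so $T$ steps complete the interaction. Every step that we execute creates a new node, even if its transcript has been seen before. The nodes thus form a tree.

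A step that returns the commitments of line 2 gives \emph{birth} to an \emph{instance}, by which we mean the corresponding session in the whole subtree below this step. A step that sends a string $r$ for slot $j$ of an instance is a \emph{draw} of this slot. A draw is \emph{answered} when this step, or a step below it, returns the valid openings requested. An instance is \emph{solved} as soon as two different draws of one of its slots have been answered, anywhere in the tree. If the two strings differ, we then know both shares of some pair, and we store their sum $\tilde e$.

The procedure $\Step(v)$ executes one step from $v$ and records its outcome. It generates keys and draws honestly. To produce $\alpha$, it samples $(\alpha,z)\gets\mathrm{HV}(x,\rho,\tilde e)$, and it sends the stored $z$ if the verifier later opens $e=\tilde e$. If the step returns an answer to slot $N$ of an instance, and this instance is still unsolved after the answer is recorded, then $\Step$ returns $\bot$. All our procedures return $\bot$ on input $\bot$. Finally, the whole simulation \emph{aborts} if two draws give the same string, or if a valid opening in line 7 has $e\neq\tilde e$.

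We first study our procedures in an \emph{ideal experiment}, which differs in three ways. All replies are those of the honest prover, who holds a witness. The experiment never aborts. Lastly, where $\Step$ would return $\bot$ because of an instance $\sigma$, it returns the new node, marked as \emph{stuck by $\sigma$}. A procedure that receives a stuck node makes its prescribed number of steps honestly, keeps the mark, and neither rewinds nor records anything.

We identify the output of a procedure with the path that leads to it from the input. A procedure is \emph{exact} if, conditionally on everything that precedes the call, this path is distributed as an honest continuation of the input. It is \emph{$\delta$-safe} if, under the same conditioning, its output is stuck by an instance born during the call with probability at most $\delta$. Safety says nothing about older instances.

\begin{algorithm}[t]
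\caption{$\Chunk(v,\ell,\cA)$}\label{alg:chunk}
\begin{algorithmic}
\REQUIRE a node $v$, a length $\ell$, and a procedure $\cA$ that advances by at least $\ell$ steps
\FOR{$t=1,\dots,\ell$}
\STATE \emph{Look-aheads:} run $\cA(v)$ a total of $K$ times, keeping only the recorded answers
\STATE $v\gets\Step(v)$
\ENDFOR
\RETURN $v$
\end{algorithmic}
\end{algorithm}

Our first procedure is given in Algorithm~\ref{alg:chunk}. It is exact, since look-aheads leave $v$ unchanged and each step uses fresh coins. A slot drawn on the output path of a chunk is \emph{missed} if it is answered on this same path, the path was not stuck before that step, and its instance is unsolved just after the answer.

\begin{lemma}\label{lem:short}
Let $\cA$ be exact and $\delta$-safe. Suppose that the chunk is about to start its look-aheads from a node $v$ that is not stuck, and that the next step is a draw. Conditionally on the past, this slot is missed with probability at most
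\begin{equation}
\delta+\frac{T+1}{K+1}\,.
\end{equation}
\end{lemma}
\begin{proof}
Call \emph{old} the at most $T$ instances born on the path from the root to $v$. An old instance is \emph{doomed} if its slot $N$ has been drawn on this path, and it would remain unsolved if that draw were answered now. Below $v$, this is the only draw of the instance that can be answered. Hence, until the chunk ends, any path that answers it is stuck from then on.

An old instance that is not doomed makes at most one of the $K$ look-aheads stuck. Indeed, if its slot $N$ has already been drawn on the path to $v$, it makes none stuck. Otherwise, two look-aheads that answer its slot $N$ use different draws, so the instance is solved at the second answer.

Let $G$ be the following property of a continuation of $v$: the slot is answered within the number of steps left in the chunk, and no doomed instance has its slot $N$ answered earlier. Let $p$ be the probability of $G$ for an honest continuation. Let $Y$ count the look-aheads whose output satisfies $G$ and is not stuck by an instance born during the look-ahead. By exactness and safety, each look-ahead is counted with conditional probability at least $y=\max\{p-\delta,0\}$. Therefore $Y$ stochastically dominates $\Bin(K,y)$.

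Suppose that the slot is missed. Then the path of the chunk satisfies $G$. Moreover, no look-ahead has recorded an answer to its own draw of the slot, or else the instance would be solved. Each look-ahead counted by $Y$ was thus stuck before reaching the answer, by an old instance which, by $G$, is not doomed. It follows that $Y\leq T$. Given the look-aheads, the path of the chunk satisfies $G$ with probability $p$, so the probability of a miss is at most
\begin{equation}
p\,\Prob{\Bin(K,y)\leq T}\quad\leq\quad\delta+\sum_{i=0}^{T}y\,\Prob{\Bin(K,y)=i}\,.
\end{equation}
The identity $y\,\Prob{\Bin(K,y)=i}=\frac{i+1}{K+1}\,\Prob{\Bin(K+1,y)=i+1}$ completes the proof.
\end{proof}

Lemma~\ref{lem:short} makes no assumption on the state of the old instances. This is why we will be able to nest look-aheads without reserving some slots for each level. However, each level multiplies the running time by a polynomial in $T$, so the length of the look-aheads has to decrease quickly from one level to the next.

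\section{Long slots through random selection among parallel runs}\label{sec:long}

We now join $2^{\Theta(N)}$ consecutive chunks at a polynomial cost. Set
\begin{equation}\label{eq:parameters}
h=\min\big\{\lfloor N/2\rfloor-1,\ \lceil\log T\rceil\big\},\qquad \delta=\frac1{2T^2},\qquad K=2T^2(T+1),\qquad M=\big\lceil(4T^3)^{1/h}\big\rceil\,.
\end{equation}
With these values, the bound of Lemma~\ref{lem:short} is at most $T^{-2}$. We define $\Run_0=\Step$ and, for $k\geq1$, $\Run_k(v)=\Block_k(v,h)$, where $\Block_k$ is given in Algorithm~\ref{alg:block}. The procedure $\Run_k$ advances by $2^{hk}$ steps, divided into $2^h$ chunks.

\begin{algorithm}[t]
\caption{$\Block_k(v,i)$}\label{alg:block}
\begin{algorithmic}
\REQUIRE a node $v$ and an integer $0\leq i\leq h$
\IF{$i=0$}
\RETURN $\Chunk(v,2^{h(k-1)},\Run_{k-1})$
\ENDIF
\FOR{$m=1,\dots,M$}
\STATE $u_m\gets\Block_k\big(\Block_k(v,i-1),\,i-1\big)$
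\ENDFOR
\STATE \emph{Selection:} sample $I$ uniformly in $\{1,\dots,M\}$
\RETURN $u_I$, even if it is $\bot$
\end{algorithmic}
\end{algorithm}

These procedures are exact by induction on $i$, because each run is an honest continuation and $I$ is independent of the runs. Consider one call to $\Run_k$. A slot drawn and answered on its output path is \emph{short} if the two events lie in the same chunk, and \emph{long} otherwise.

\begin{lemma}\label{lem:long}
Let $k\geq1$ and $s\geq0$. Conditionally on the past, the output of $\Run_k$ is stuck by an instance that is born during the call and has at least $s$ long slots with probability at most $T\,M^{h-s}$.
\end{lemma}
\begin{proof}
We only consider the selections made by $\Block_k$, and ignore those inside look-aheads. Outside look-aheads, each of the at most $T$ non-idle steps is executed at most $M^h$ times. At most $TM^h$ instances are thus born there, and the output path contains no other birth. We number these instances in order of birth. It suffices to prove the bound $M^{-s}$ for the instance $\sigma$ with a given number.

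Let $f_j$ be the first draw of slot $j$ of $\sigma$ to be answered, if there is one. We call a selection \emph{critical} if, at the time it is made, one of its $M$ runs contains some $f_j$ that has already been answered. Its \emph{target} is the run containing $f_j$ for the least such $j$. Both notions are determined before $I$ is sampled. Consequently, the probability that there are at least $s$ critical selections, and that the first $s$ of them all pick their targets, is at most $M^{-s}$.

Suppose now that the output is stuck by $\sigma$. When this happened, the $N$ draws of $\sigma$ on the output path had been answered and $\sigma$ was unsolved. These draws are therefore $f_1,\dots,f_N$. Since they lie on the output path, every critical selection has picked its target.

It remains to count the critical selections. For a long slot $j$ of $\sigma$, consider the smallest block of the output path that contains both its draw and its answer. The selection of this block is critical, and the midpoint of the block separates the draw from the answer. Different slots of $\sigma$ occupy disjoint intervals of the path, so they give different blocks. There are thus at least as many critical selections as long slots.
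\end{proof}

This proof uses nothing about the distribution of the runs. In particular, it does not matter that the discarded runs may be stuck. Every session has either three short slots or $N-2$ long ones, so the two lemmas together cover all cases.

\begin{lemma}\label{lem:safe}
For every $k\geq0$, the procedure $\Run_k$ is $\delta$-safe.
\end{lemma}
\begin{proof}
The case $k=0$ holds because a single step cannot contain both the birth of an instance and its last slot. Let $k\geq1$, and assume that $\Run_{k-1}$ is $\delta$-safe. As $N-2\geq2h$, Lemma~\ref{lem:long} bounds the contribution of the instances with at least $N-2$ long slots by $TM^{-h}\leq\delta/2$.

Any other instance that is born during the call and makes the output stuck has at least three short slots, all of which are missed. To bound this event, we sample in advance the selections of $\Block_k$ for this call, and condition on them. This determines which executions of $\Chunk$ form the output path, and leaves the coins used inside them unaffected. Fix a position of birth on this path and three slot numbers. Whether one of these slots is missed is decided before the look-aheads that precede the next draw of the instance on the path. By three successive applications of Lemma~\ref{lem:short}, all three slots are missed with probability at most $T^{-6}$. A union bound gives
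\begin{equation}
T\binom N3T^{-6}\quad\leq\quad\frac1{6T^2}\quad\leq\quad\frac\delta2\,,
\end{equation}
which completes the induction.
\end{proof}

The error $\delta$ does not grow with the depth, but it is not negligible. We reduce it with one last chunk, long enough for all slots to be short.

\begin{theorem}\label{th:upper}
Assume that collision-resistant hash functions exist, and let $N\geq4$ satisfy $N=\Omega(\log n)$. Then $\Pi_N$ is black-box concurrent zero knowledge. For every polynomial $T\geq\max\{n,N\}$, the simulator always makes at most
\begin{equation}\label{eq:queries}
T^{\,24+60\log T/N}
\end{equation}
queries, and its running time is at most a fixed polynomial in this quantity.
\end{theorem}
\begin{proof}
Let $\lambda=\lceil\log T/h\rceil$, so that $\Run_\lambda$ advances by at least $T$ steps. The simulator outputs the transcript of $\Chunk(v_0,T,\Run_\lambda)$, where $v_0$ is the root.

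\emph{Running time.} Let $C_k\geq1$ bound the number of steps executed by $\Run_k$, with $C_0=1$. Since $2^h\leq2T$, we have $M^h\leq2^h\cdot4T^3\leq8T^4$, and $2^{hk}\leq2T^2$ for $k\leq\lambda$. As $T\geq4$, we also have $K+1\leq3T^3$. We may therefore take
\begin{equation}
C_k\quad=\quad M^h\,2^{hk}\,(K+1)\,C_{k-1}\quad\leq\quad48\,T^9\,C_{k-1}\quad\leq\quad T^{12}\,C_{k-1}\,.
\end{equation}
The simulator makes at most $1+T(K+1)C_\lambda\leq T^{12(\lambda+1)}$ queries. Finally, $\lfloor N/2\rfloor-1\geq N/5$ gives $\lambda\leq1+5\log T/N$, which proves \eqref{eq:queries}. This bound is polynomial in $n$, because $\log T=O(\log n)=O(N)$.

\emph{The ideal experiment.} By exactness, the ideal output is distributed as the real transcript. If it is stuck, then some instance has missed all of its slots in the outer chunk. By Lemmas~\ref{lem:short} and~\ref{lem:safe}, applied to the $N$ slots in turn, this has probability at most $T\cdot T^{-2N}\leq n^{-N}$.

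\emph{Indistinguishability.} Let $H_0$ be the simulator. Let $H_1$ be obtained by replacing each call to $\mathrm{HV}(x,\rho,\tilde e)$ with an honest pair $(\alpha,z)$ for the challenge $\tilde e$. Both run in polynomial time, and neither uses the coins behind these pairs. A hybrid argument over the calls shows that their outputs are computationally indistinguishable.

Let $H_2$ be the ideal experiment with stuck nodes replaced by $\bot$. Its output is within statistical distance $n^{-N}$ of the real transcript. The honest $\alpha$ does not depend on the challenge, so $H_1$ and $H_2$ can be coupled to coincide unless $H_1$ aborts. Two of the polynomially many draws give the same string with negligible probability. If a valid opening has $e\neq\tilde e$, then one of the two shares used to compute $\tilde e$ has been opened to two different values. This also has negligible probability: otherwise, a circuit that runs $H_1$ with the witness, and plants a given commitment key at a random step, would break the binding property. Hence the output of $H_0$ is indistinguishable from the real transcript.
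\end{proof}

\begin{corollary}\label{cor:upper}
Assume that collision-resistant hash functions exist. For every $\varepsilon>0$, every language in $\NP$ has a black-box concurrent zero-knowledge proof with $\varepsilon\log n+O(1)$ rounds and strict polynomial-time simulation.
\end{corollary}
\begin{proof}
We may assume that $\varepsilon$ is rational. Take $N=\lfloor\varepsilon\log n\rfloor+4$ in Theorem~\ref{th:upper}, and enlarge $T$ if necessary.
\end{proof}

For example, with $N=\log n$ slots, a verifier that sends $n^D$ messages is simulated in time $n^{O(D^2)}$. When $N=\omega(\log n)$, the exponent in \eqref{eq:queries} tends to $24$, and we recover the uniform overhead of \cite{prs}.

\section{From rewinding trees to lower bounds}\label{sec:lower}

We now prove that the term $\log T/N$ in the exponent is unavoidable. Here, $(P,V)$ is any proof or argument with $N\geq2$ rounds, whose messages are $v_1,p_1,\dots,v_N,p_N$. We use the framework of \cite{gk,kpr,rosen,ckpr}: the verifier derives its coins and its decisions to abandon sessions from a hash of the transcript, and an accepted session that was never usefully rewound yields a cheating prover. Our schedule is different, as it contains sessions with many overlapping timings. In Section~\ref{sec:windows}, we show that every small tree has a path along which $N$ suitably timed messages are rewound little. In Section~\ref{sec:gates}, we build a verifier that has a session for this timing, and we conclude in Section~\ref{sec:necessary}.

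\subsection{Thin windows in small trees}\label{sec:windows}

Fix an integer $d$. A \emph{timing} is a sequence $1\leq s_1<\dots<s_N\leq2^d$ whose gaps $s_{i+1}-s_i$ are strictly decreasing powers of two. A timing is determined by $s_1$ and its set of gaps, so there are at most $2^{2d}$ of them.

A \emph{window} in a rooted tree is a sequence of nodes $w_1,\dots,w_N$ on a path from the root, whose depths form a timing. We write $w_0$ for the parent of $w_1$. For $1\leq i<N$, let $B_i$ be the set of descendants of $w_{i-1}$ at depth $s_i$ that have a descendant at depth $s_{i+1}-1$. Note that $w_i\in B_i$.

\begin{lemma}\label{lem:window}
Let $c\geq1$ and $d\geq20cN$. Every tree with at most $2^{cd}$ nodes and height at least $2^d$ contains a window such that
\begin{equation}
\prod_{i=1}^{N-1}|B_i|\quad\leq\quad2^d\,.
\end{equation}
\end{lemma}
\begin{proof}
We construct nodes $x_k$ and powers of two $\ell_k$ such that $x_k$ has height at least $\ell_k$, starting from the root and $\ell_0=2^d$. Let $Z_k$ be the number of descendants of $x_k$ at distance at most $\ell_k$, and let $R=2^{8c}$.

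Suppose that $\ell_k\geq4$. Let $a_k(y)$ be the number of descendants of $x_k$ at distance exactly $\ell_k/2$ that have height at least $y$. This function is non-increasing, and $a_k(\ell_k/2)\geq1$. Starting from $y=\ell_k/2$, divide $y$ by $4$ as long as $y\geq4$ and $a_k(y/4)>R\,a_k(y)$. Let $j_k$ be the number of divisions, and $\ell_{k+1}$ the final value of $y$. Among the $a_k(\ell_{k+1})$ nodes counted, let $x_{k+1}$ be one with the fewest descendants at distance at most $\ell_{k+1}$. These sets of descendants are disjoint and lie within distance $\ell_k$ of $x_k$. Hence
\begin{equation}\label{eq:gain}
R^{j_k}\quad\leq\quad a_k(\ell_{k+1})\quad\leq\quad Z_k/Z_{k+1}\,.
\end{equation}
We stop at the first index $J$ with $\ell_J<4$, so that $J\leq d$. Multiplying the inequalities \eqref{eq:gain} gives $\sum_kj_k\leq d/8$. Since $d-1\leq\log(\ell_0/\ell_J)=\sum_{k<J}(1+2j_k)$, we get $J\geq3d/4-1$.

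For $1\leq k<J$, let $b_k=a_{k-1}(\ell_k/2-1)$. This counts the descendants of $x_{k-1}$ at the depth of $x_k$ that reach the depth just above $x_{k+1}$. As $\ell_k\geq4$, we have $\ell_k/2-1\geq\ell_k/4$, and the stopping rule gives $b_k\leq R\,a_{k-1}(\ell_k)$. By \eqref{eq:gain},
\begin{equation}
\sum_{k=1}^{J-1}\log b_k\quad\leq\quad 8cd+cd\,.
\end{equation}
The range $1,\dots,J-1$ contains at least $15c-2\geq9c$ disjoint intervals of $N$ indices. On one of them, say $k,\dots,k+N-1$, the sum is at most $d$. Take $w_i=x_{k+i-1}$. The gaps $\ell_{k+i-1}/2$ are strictly decreasing powers of two, and $|B_i|\leq b_{k+i-1}$, where for $i=1$ we use that $w_0$ descends from $x_{k-1}$.
\end{proof}

\subsection{A verifier for all timings}\label{sec:gates}

Let $c\geq1$ and $d\geq20cN$ be such that $W=2^{cd}$ is an integer. A \emph{type} consists of a timing and positive integers $g_1,\dots,g_{N-1}$ with sum at most $2d$. There are at most $2^{4d}$ types. Our verifier runs $2^{7d}$ sessions of each type, and thus sends at most $N2^{11d}\leq2^{12d}$ messages.

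The interaction is divided into $2^d$ phases. In this section, a \emph{node} of depth $t$ is the pair formed by $t$ and a transcript of the first $t$ phases. We may assume that prover messages have a fixed polynomial length. Each node receives a random \emph{label}, which contains, for every session, a random tape for $V$ and a string of $2d$ bits. On a given path, a session of type $(s,g)$ behaves as follows.
\begin{itemize}
\item It takes its random tape from the label of the node of depth $s_1-1$.
\item For $i<N$, its \emph{gate} $i$ is open if its string in the label of the node of depth $s_i$ starts with $g_i$ zeros.
\item If gates $1,\dots,i-1$ are open, it sends the honest message $v_i$ in phase $s_i$ and receives $p_i$. Otherwise it stays silent.
\end{itemize}
Within a phase, sessions speak in a fixed order. All messages of the verifier in phase $t+1$ are determined by the node of depth $t$. A node of depth $t$ is \emph{dead} if some session with $s_N=t$ and all gates open is rejected by $V$, and \emph{live} otherwise. The verifier halts at dead nodes, at depth $2^d$, and on transcripts that are inconsistent with its own messages.

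To answer a query, the verifier reads it from the root, and \emph{explores} the at most $2^d+1$ nodes on its way. We say that a session $\tau$ of type $(s,g)$ is \emph{exposed} at an explored live node $u$ of depth $s_1-1$ if the following two conditions hold.
\begin{enumerate}
\item For each $1\leq i<N$, all explored live descendants of $u$ at depth $s_{i+1}-1$ for which gates $1,\dots,i$ of $\tau$ are open have the same ancestor at depth $s_i$.
\item At some explored descendant of $u$ of depth $s_N$, all gates of $\tau$ are open and $V$ accepts $\tau$.
\end{enumerate}

\begin{lemma}\label{lem:exposed}
Let the labels be independent and uniform, and consider any algorithm whose queries explore at most $W$ nodes. With probability at least $9/10$, either it explores no live node of depth $2^d$, or some session is exposed at the end of its execution.
\end{lemma}
\begin{proof}
We sample $W$ labels in advance, and give the $j$-th label to the $j$-th node explored. For a type $(s,g)$, a \emph{demand} consists of disjoint sets $I_1,\dots,I_{N-1}\subset\{1,\dots,W\}$ with $|I_i|\leq2^{g_i-1}$, each with a distinguished element. A session of this type \emph{meets} the demand if, for every $i$, its string starts with $g_i$ zeros in the distinguished label of $I_i$, and in no other label of $I_i$. Sessions meet a given demand independently, each with probability at least
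\begin{equation}
\prod_{i=1}^{N-1}2^{-g_i}\big(1-|I_i|\,2^{-g_i}\big)\quad\geq\quad2^{-2d-N}\quad\geq\quad2^{-3d}\,.
\end{equation}
Since $N(cd+1)\leq d^2\leq2^d$, each type has at most $(W+1)^{N2^{2d}}\leq2^{2^{3d}}$ demands. The probability that some demand is met by no session is therefore at most $2^{4d}\,2^{2^{3d}}\exp(-2^{4d})\leq1/10$.

Assume that all demands are met, and that a live node of depth $2^d$ is explored. We apply Lemma~\ref{lem:window} to the tree of explored live nodes, and set $g_i=\lceil\log|B_i|\rceil+1$. Then $\sum_ig_i\leq d+2N\leq2d$, so the window and these integers define a type. The sets $B_i$, with distinguished elements $w_i$, define a demand. Let $\tau$ be a session that meets it. We claim that $\tau$ is exposed at $w_0$.

The second condition holds at $w_N$, because this node is live and all gates of $\tau$ are open on its path. For the first, we prove by induction on $i$ that the common ancestor is $w_i$. Let $y$ be an explored live descendant of $w_0$ at depth $s_{i+1}-1$, with gates $1,\dots,i$ open. Then $y$ descends from $w_{i-1}$: this is given for $i=1$, and otherwise follows from the induction hypothesis applied to its ancestor of depth $s_i-1$. The ancestor of $y$ at depth $s_i$ thus belongs to $B_i$. Its gate $i$ is open, so it is $w_i$.
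\end{proof}

\subsection{Necessary condition for efficient simulation}\label{sec:necessary}

An exposed session has been accepted although the verifier answered only one sequence of prover messages in it. Soundness makes this unlikely on false statements, which gives a way to decide the language.

\begin{theorem}\label{th:lower}
Let $(P,V)$ be an $N$-round proof or argument for $L$, and let $T$ and $Q$ be polynomials. Suppose that $T$-bounded concurrent verifiers have a black-box simulator with expected running time at most $Q$, and set $d=\lfloor(\log T)/12\rfloor$. If, for all large $n$,
\begin{equation}\label{eq:condition}
\log Q\quad\leq\quad\frac{d^2}{20N}-d-4\,,
\end{equation}
then $L\in\BPP$.
\end{theorem}
\begin{proof}
Let $W=2^{d+4}Q$ and $c=(\log W)/d$. Then $c\geq1$, and \eqref{eq:condition} gives $d\geq20cN$. On input $x$, we run the simulator for at most $4Q$ steps against the verifier of Section~\ref{sec:gates}, sampling labels when they are first needed, and we submit its output as one more query. This explores at most $(2^d+1)(4Q+1)\leq W$ nodes. We accept if a live node of depth $2^d$ has been explored. The procedure runs in polynomial time.

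Let $x\in L$. The acceptance probability is unchanged if labels are computed by a random function from a $W$-wise independent family, and each such function defines a $T$-bounded verifier of polynomial size. In a real interaction, the tapes of the sessions are independent and uniform. By completeness, the transcript reaches a live node of depth $2^d$ except with negligible probability. A polynomial-size circuit that knows the function can test this property, so the output of the simulator also has it except with negligible probability. By Markov's inequality, we accept with probability at least $3/4-o(1)$.

Let $x\notin L$, and let $\eta$ be the probability that some session is exposed. We build a prover that convinces the honest verifier. It guesses a session $\tau$, the rank in the order of exploration of a node $u$ at which $\tau$ is exposed, and the rank of the first node $u'$ that satisfies the second condition for $\tau$ and $u$. It then runs the procedure above, letting the tape of the external verifier play the role of the tape of $\tau$ in the label of $u$.

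Below $u$, the message $v_{i+1}$ of $\tau$ is needed only at live nodes of depth $s_{i+1}-1$ with gates $1,\dots,i$ open. By the first condition, all these nodes contain the same $p_1,\dots,p_i$. The prover obtains $v_{i+1}$ from the external verifier the first time it is needed, and reuses it afterwards. It treats as a rejection each verdict on $\tau$ below $u$ that is needed before $u'$, and it forwards the message $p_N$ found in $u'$. If the guesses are correct, this reproduces the procedure up to $u'$, and the external verifier accepts. This polynomial-time prover succeeds with probability at least $\eta/(2^{11d}W^2)$, so $\eta$ is negligible. By Lemma~\ref{lem:exposed}, we accept with probability at most $1/10+o(1)$.
\end{proof}

\begin{corollary}\label{cor:lower}
Suppose that $L$ has an $N$-round black-box concurrent zero-knowledge proof or argument. If $N=O(\log n)$ and the overhead is uniform, or if $N=o(\log n)$, then $L\in\BPP$.
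\end{corollary}
\begin{proof}
In the first case, let $N\leq C\log n$ and $Q=(nT)^a$, and take $T=n^D$ for an integer $D\geq260\,C\,(26a+2)$. For large $n$, we have $d\geq D\log n/13$, and thus $\log Q+d+4\leq(26a+2)\,d\leq d^2/(20N)$. In the second case, take $T=n$. The right-hand side of \eqref{eq:condition} is then $\omega(\log n)$, while $\log Q=O(\log n)$.
\end{proof}

The growth of the simulator's degree in Corollary~\ref{cor:upper} is therefore necessary. With $\log n$ rounds and a large constant $D$, the optimal time against $n^D$ messages is $n^{\Theta(D^2)}$ for every language in $\NP\setminus\BPP$, under the assumption of Theorem~\ref{th:upper}.

\section{Conclusion}

We have shown that, under collision-resistant hashing, any positive multiple of $\log n$ rounds is enough for black-box concurrent zero-knowledge proofs for $\NP$, and that the exponent $1+\log T/N$ of our simulator is optimal up to a constant factor. This determines the round complexity for both readings of polynomial-time simulation: it is $\Theta(\log n)$ under the definition of \cite{ckpr}, and the $\omega(\log n)$ rounds of \cite{prs} are exactly what uniform overhead requires. We made no attempt to optimize the constants in the exponent, and their true value remains open. It would also be interesting to know whether random selection among runs saves rounds in other settings that rely on the same preamble, such as resettable and concurrent non-malleable zero knowledge.

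\end{document}
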